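# All hexagonal 3-webs of circles: a solution of the Blaschke–Bol problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all hexagonal 3-webs of circular arcs in the plane, with no assumption of algebraicity, degree or symmetry. They form seven types. In particular, each of the three families of circles lies on an algebraic curve of degree at most three. We also classify the irreducible non-planar polar curves. They are twisted cubics: Agafonov's family and two families missing from his classification.

## 1. Introduction

A *circular 3-web* consists of three smooth, pairwise transversal foliations $\mathcal F_1,\mathcal F_2,\mathcal F_3$ of a domain in $\mathbb C\cup\{\infty\}$ by arcs of circles. Straight lines count as circles. The web is *hexagonal* if the foliations have local submersive first integrals with $u_1+u_2+u_3=0$. In 1938 Blaschke and Bol [BB, p. 31] asked for all such webs. All statements below are local.

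### Previous results

Circles correspond to points of $\mathbb P^3$, so a web determines a *polar curve*.

- Volk [V] and Strubecker [St] settled the case of a planar polar curve.
- Blaschke and Bol [BB], Wunderlich [W] and Nilov [N] constructed further examples.
- Shelekhov [Sh] classified the webs formed by three pencils.
- Agafonov [A1] treated reducible polar curves of degree three, and webs with a one-parameter Möbius symmetry.
- In [A2] Agafonov found a two-parameter family with polar twisted cubic, and stated that there are no other such webs.

These are the strongest results known to me. Each classification assumes a symmetry or a special polar curve. Algebraicity of the polar curve had only been observed in examples [A1, A2].

### Notation

Let $V=\mathbb R^4$ carry the form $q(x)=\langle x,x\rangle$ of signature $(3,1)$. A point $z$ is represented by the null vector
$$x=(2\operatorname{Re}z,\ 2\operatorname{Im}z,\ 1-|z|^2,\ 1+|z|^2).$$
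We identify $\ell\in V$ with the linear form $\langle\ell,\cdot\rangle$, so products $\ell\ell'$ are quadratic forms. Evaluating at $x$ turns forms into functions of $z$. A circle has an equation $\ell=0$ with $q(\ell)>0$.

Let $V_i\subset V$ be the span of the circles of $\mathcal F_i$, and let $N_i$ be their Zariski closure in $\mathbb{CP}^3$. The polar curve is $N=N_1\cup N_2\cup N_3$, although a priori it need not be one-dimensional. A *base point* of $\mathcal F_i$ is a real point lying on all its circles.

If $N_i$ is a line, we call it a *pencil*. In a suitable Möbius coordinate, a pencil consists of the trajectories of a one-parameter group of rotations, homotheties or translations. This group is its *flow*.

For a conic $\ell_0+t\ell_1+t^2\ell_2$ in $\mathbb P^3$, put $E=\ell_1^2-4\ell_0\ell_2$. The cone $E=0$ and the conic determine each other. Conics *have the same envelope* if their forms $E$ are proportional modulo $q$.

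### Results

**Theorem 1.** *A circular 3-web is hexagonal if and only if, after renumbering the foliations and applying a Möbius transformation, it has one of the following types.*

**I.** $N$ is a plane cubic, possibly reducible.

**II.** $N_1$ is a pencil whose flow preserves $\mathcal F_2$ and $\mathcal F_3$.

**III.** The $N_i$ are the three pencils of circles through two of three given points.

**IV.** The $N_i$ are conics with the same envelope. Either they are distinct, or $N_1\ne N_2=N_3$ and $\mathcal F_2$ has a base point.

**V.** $\mathcal F_1$ and $\mathcal F_2$ have complex-valued first integrals $\alpha$ and $\beta$, each running along a fixed circle, such that either

- $z=\alpha\beta$, and $\mathcal F_3$ is $|z|=\text{const}$ or $\arg z=\text{const}$; or
- $z=\alpha+\beta$, and $\mathcal F_3$ is $\operatorname{Re}z=\text{const}$.

**VI.** For some basis $\ell_0,\dots,\ell_3$ of $V\otimes\mathbb C$, the curve $N$ is as in the table and $q\in W$.

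| | $N$ | generators of the vector space $W$ |
|---|---|---|
| (a) | three non-coplanar lines $\ell_j+t\ell_k$ | $\ell_0^2,\ \ell_1^2,\ \ell_2^2,\ \ell_3^2$ |
| (b) | the conic $\ell_0+t\ell_1+t^2\ell_2$ and the line $\ell_0+t\ell_3$ | $\ell_0^2,\ \ell_1^2-2\ell_0\ell_2,\ \ell_2^2,\ \ell_3^2$ |
| (c) | $\ell_0+t\ell_1+t^2\ell_2+t^3\ell_3$ | $\ell_0^2,\ \ell_1^2-2\ell_0\ell_2,\ \ell_2^2-2\ell_1\ell_3,\ \ell_3^2$ |

**VII.** $\mathcal F_1,\mathcal F_2$ consist of straight lines, and $N_3$ is a pencil whose equations lie in the following space $W$ of quadratic polynomials. Here $\ell_0,\ell_1,\ell_2$ is a basis of the complex-valued affine functions on $\mathbb R^2$.

| | $N_1,\ N_2$ | generators of $W$ |
|---|---|---|
| (a) | $\ell_0+t\ell_1$ and $\ell_0+t\ell_2$ | $\ell_0^2,\ \ell_1^2,\ \ell_2^2$ |
| (b) | both equal to $\ell_0+t\ell_1+t^2\ell_2$ | $\ell_0^2,\ \ell_1^2-2\ell_0\ell_2,\ \ell_2^2$ |

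The types overlap in special cases. Types I–III are classical. Type IV is Wunderlich's web with its degenerations; compare the webs on cyclides in [PSS]. Types VI and VII have polar curves of degree three, the setting of [Sh, A1, A2].

The main new assertion is that **the list is complete**. I have also found only special cases of type V in the literature, such as Nilov's third example. A simple web of type V consists of the circles of radius $r$ centred on $|z|=R$, the circles of radius $R$ centred on $|z|=r$, and a family of parallel lines.

**Corollary 2.** *For a hexagonal circular 3-web, each $N_i$ is an algebraic curve of degree at most $3$, and $\deg N\le6$. If $\deg N_i=3$, then $N=N_i$. Both bounds are attained.*

**Corollary 3.** *The irreducible non-planar polar curves of hexagonal circular 3-webs are exactly the real twisted cubics $\sum_{j=0}^3t^j\ell_j$ for which the sphere has the equation*
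$$\lambda_0\ell_0^2+\lambda_1(\ell_1^2-2\ell_0\ell_2)+\lambda_2(\ell_2^2-2\ell_1\ell_3)+\lambda_3\ell_3^2=0,\tag{1}$$
*where $\lambda$ is one of*

1. $(\mu,-1,1,-\nu)$ *with* $\mu<1<\nu$;
2. $(\mu,1,1,\nu)$ *with* $\mu<0$, $\nu>1$;
3. $(1,0,1,-\nu)$ *with* $\nu>0$.

*Different $\lambda$ in this list give Möbius inequivalent curves.*

Family 1 is that of [A2, Theorem 1], with $\mu=1-x_0^2$ and $\nu=1+m^2x_0^2$. Families 2 and 3 are missing there. In them, one of the circles $t=0,\infty$ is imaginary or a point. For example, family 3 consists of the circles
$$t^3+t^2\operatorname{Re}z+\tfrac t2(|z|^2-\nu)+\operatorname{Im}z=0.$$
The three roots satisfy $t_1^2t_2^2t_3^2+t_1^2+t_2^2+t_3^2=\nu$.

### Method

Two circles of the web through a point meet again at a second point. We show that either their angle is a sum of functions of the two circles, or the two points are conjugate under an automorphism of a differential field. Both alternatives are very restrictive.

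The second alternative is an algebraic relative of the boundary and branching arguments in [Sh, ESS]. The first leads to products of circles, as in [FMR], and to fractional bilinear parametrizations, as in [SK].

We use four standard facts.

- **(T1)** A web with first integrals $u,v,F(u,v)$ is hexagonal if and only if $\partial_u\partial_v\log|F_u/F_v|=0$ [BB].
- **(T2)** The lines of a hexagonal rectilinear 3-web lie on a cubic in the dual plane (Graf–Sauer; see [BB]).
- **(T3)** A surface in $\mathbb{RP}^3$ with two transversal foliations by line segments lies in a plane or a smooth quadric.
- **(T4)** An invertible regular function on a product of irreducible complex varieties is a product of invertible functions on the factors [R].

Throughout, *bilinear* means of degree at most one in each of two variables.

## 2. The listed webs are hexagonal

For types I–III see [V, St, W, BB]. In type V, one of $\log|z|$, $\arg z$, $\operatorname{Re}z$ is a first integral of $\mathcal F_3$. It is a function of $\alpha$ plus a function of $\beta$, so (T1) applies.

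For the remaining types it suffices to find first integrals, possibly complex-valued, with
$$T_3=f(T_1,T_2)/g(T_1,T_2),\qquad f,g\text{ bilinear}.\tag{2}$$
Indeed, $g\,\partial_1f-f\,\partial_1g$ depends only on $T_2$, and $g\,\partial_2f-f\,\partial_2g$ depends only on $T_1$. So (T1) holds on a dense set, and hence everywhere. Let $t_i$ be the parameter on $N_i$ of the circle of $\mathcal F_i$ through a point.

**Types VI and VII.** Put $T_i=t_i^{-2}$. By Vieta's formulas, the generators of $W$ divided by $\ell_0^2$ are, up to signs and numbering:

- in VI(a), either $1,T_1,T_2,T_3$ or $1,T_1,T_1T_2,T_1T_2T_3$;
- in VI(b), $1,\ T_1+T_2,\ T_1T_2,\ T_3$;
- in VI(c), $1$ and the elementary symmetric functions of $T_1,T_2,T_3$;
- in VII, either $1,T_1,T_2$ or $1,\ T_1+T_2,\ T_1T_2$.

In VI the equation $q=0$ gives (2). In VII a ratio of two elements of $W$ is a first integral of $\mathcal F_3$, which again gives (2).

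**Type IV.** We claim that $t_i$ is a projective parameter on a generic circle $b$ of $\mathcal F_j$, for $j\ne i$.

Parametrize $b$ by a quadratic polynomial $x(\tau)$ and $N_i$ by a quadratic polynomial $\ell(t)$. Put $P(t,\tau)=\langle\ell(t),x(\tau)\rangle$. The form $E$ of $N_j$ is a square on the plane $b=0$. Since the envelopes agree, the discriminant of $P$ in $t$ is a square. Its two roots $t(\tau)$ are therefore rational functions whose degrees sum to at most two.

If $N_i\neq N_j$, then $b\notin N_i$, so neither root is constant and both have degree one. If $N_i=N_j$, the base point gives a factor of $P$ depending only on $\tau$, so the nonconstant root has degree one. This proves the claim.

Thus $t_3$ is a Möbius function of each of $t_1,t_2$ separately. It is rational, because a cross-ratio recovers it from $t_1$ and its restrictions to three fixed values of $t_1$. In lowest terms it has the form (2). ∎

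## 3. Analyticity and a dichotomy

From now on the web is hexagonal, and $u_1+u_2+u_3=0$. Let $a_i(u_i)$ be a unit vector representing the circle of $\mathcal F_i$. Two of the foliations cannot belong to one pencil, so $\dim(V_i+V_j)\ge3$ for $i\ne j$.

**Lemma 4.** *The functions $a_i(u_i)$ and $z(u_1,u_2)$ are real analytic.*

*Proof.* Fix small distinct numbers $h_1=0,h_2,h_3$. Let $F(\tau)$ be the list of the six circles $a_1(\tau+h_r)$, $a_2(-\tau-h_r)$. The circle $a_1(\tau+\epsilon+h_r)$ passes through the three points
$$a_2(-\tau-h_j)\cap a_3(h_j-h_r-\epsilon),\qquad j=1,2,3.$$
Likewise $a_2(-\tau-\epsilon-h_r)$ passes through the three points $a_1(\tau+h_j)\cap a_3(h_r-h_j+\epsilon)$.

Transversal intersection points, and circles through three distinct points, depend analytically on their data. Hence $F(\tau+\epsilon)=\Phi(F(\tau),G(\epsilon))$ with $\Phi$ analytic and $G$ smooth. Differentiating at $\epsilon=0$ gives an analytic autonomous differential equation for $F$. So $a_1,a_2$ are analytic, and then so are $z$ and $a_3$. ∎

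Identities may therefore be checked near a generic point.

If $a_i=(X,Y,Z,U)$, then $e^{\mathrm i\theta_i}=X+\mathrm iY-(Z+U)z$ is a unit normal to this circle at $z$, and
$$\langle a_i,a_j\rangle=\cos(\theta_j-\theta_i).$$
Call the pair $(i,j)$ **additive** if $\theta_j-\theta_i$ is a function of $u_i$ plus a function of $u_j$. This notion is Möbius invariant.

Put $D_1=\partial/\partial u_2$, $D_2=\partial/\partial u_1$ and $D_3=D_1-D_2$, so that $D_iu_i=0$. Consider the field generated over $\mathbb C$ by $z,\bar z$ and all their derivatives. Let $\Omega$ be its algebraic closure, taken inside an algebraic closure of the field of meromorphic germs. The $D_i$ extend uniquely to commuting derivations of $\Omega$. Put $K_i=\ker D_i\subset\Omega$. These subfields are stable under all $D_j$, and $K_i\cap K_j=\mathbb C$ for $i\neq j$. They have three further properties.

- The vectors $x,D_ix,D_i^2x$ are independent and orthogonal to $a_i$. So $a_i$ has coordinates in $K_i$, and *it is the only circle over $K_i$ through $x$*.
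- $K_i$ and $K_j$ are linearly disjoint over $\mathbb C$. Otherwise take a shortest relation $\sum f_rg_r=0$, with $f_r\in K_i$ independent over $\mathbb C$, $g_r\in K_j$ and $g_1=1$. Applying $D_i$ shows that all $g_r$ are constant, a contradiction.
- $\Omega$ is algebraic over the compositum $K_iK_j$. Indeed, the point $x\in a_i\cap a_j$ is algebraic over this differential field, and hence so are its derivatives.

**Lemma 5.** *Let $\{i,j,k\}=\{1,2,3\}$ and $\varepsilon=e^{\mathrm i(\theta_k-\theta_j)}$. If $(j,k)$ is not additive, then $\Omega$ has an automorphism $\sigma_i$ that commutes with the derivations, fixes $K_j$ and $K_k$ pointwise, and sends $\varepsilon$ to $\varepsilon^{-1}$. It exchanges the two points of $a_j\cap a_k$.*

*Proof.* The elements $\varepsilon^{\pm1}$ are the roots of $X^2-2\langle a_j,a_k\rangle X+1$.

Suppose $\varepsilon\in K_jK_k$. Choose smooth finitely generated $\mathbb C$-algebras $R_j\subset K_j$ and $R_k\subset K_k$ that contain the coordinates of $a_j$ and $a_k$ respectively, with $\varepsilon$ in the fraction field of $R_j\otimes R_k\subset\Omega$. This tensor product is smooth, hence integrally closed. So $\varepsilon$ is a unit in it. By (T4), $\varepsilon=\varepsilon_j\varepsilon_k$ with $\varepsilon_j\in K_j$, $\varepsilon_k\in K_k$. Then $D_jD_k\log\varepsilon=0$, and the pair is additive.

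Hence $\varepsilon\notin K_jK_k$, and $\varepsilon\mapsto\varepsilon^{-1}$ extends to an automorphism of $\Omega$ over $K_jK_k$. It commutes with the derivations, since these extend uniquely to algebraic extensions. It permutes the two points of $a_j\cap a_k$, and it moves $x$ because $\varepsilon\in K_jK_k(z)$. ∎

## 4. Additive pairs

Call a pair **concurrent** if its foliations have a common base point. Sending that point to infinity shows that such a pair is additive. Call the other additive pairs **proper**.

**Lemma 6.** *Let $(1,2)$ be proper.*

(a) *There are real local coordinates $s(u_1),t(u_2)$ such that $z=f_1(s,t)/f_2(s,t)$ with $f_1,f_2$ complex bilinear. In a suitable Möbius coordinate, $z=\alpha(s)\beta(t)$ or $z=\alpha(s)+\beta(t)$, where $\alpha,\beta$ are Möbius functions.*

(b) *Each of $N_1,N_2$ is a pencil or a conic. If both are conics, they have the same envelope.*

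(c) *$N_1$ is a pencil if and only if $\theta_2-\theta_1$ depends only on $u_1$. In that case its flow preserves $\mathcal F_2$.*

(d) *$N_1\ne N_2$, and at most one of $\mathcal F_1,\mathcal F_2$ has a base point.*

*Proof.* Write $\theta_2-\theta_1=f(u_1)+g(u_2)$.

(a) Put $\vartheta=\theta_1+f=\theta_2-g$ and $Z=e^{-\mathrm i\vartheta/2}(z,1)\in\mathbb C^2=\mathbb R^4$. Parametrize a leaf of either foliation as $z=(A\tau+B)/(C\tau+D)$ with $\tau$ real. Along it, $\vartheta=\text{const}-2\arg(C\tau+D)$. So $Z$ is a real multiple of $\text{const}\cdot(A\tau+B,\,C\tau+D)$.

Thus $Z$ parametrizes a doubly ruled surface in $\mathbb{RP}^3$. If it lay in a real hyperplane $H\subset\mathbb C^2$, every ruling would meet the complex line $H\cap\mathrm iH$, and the pair would be concurrent. By (T3) it lies in a smooth quadric. The bilinear parametrization of that quadric gives $z=f_1/f_2$.

Some nonzero combination of $f_1,f_2$ has a singular coefficient matrix, so after a Möbius change of $z$ we may assume $f_2=l(s)m(t)$. Then
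$$z=A\mu(s)\nu(t)+B\mu(s)+C\nu(t)+D,\tag{3}$$
where $\mu,\nu$ are Möbius functions with denominators $l,m$. This is a sum if $A=0$, and a translate of a product otherwise.

(b) Write $f_1-zf_2=m_1+m_2s+m_3t+m_4st$ and $[jk]=\operatorname{Im}(m_j\bar m_k)$. The two families of circles are
$$[13]+([14]+[23])s+[24]s^2=0,\qquad [12]+([14]-[23])t+[34]t^2=0.\tag{4}$$
Their discriminants agree, because $[12][34]-[13][24]+[14][23]=0$.

(c) Suppose $N_1$ is a pencil and $g'\neq0$. Differentiating $\langle a_1,a_2\rangle=\cos(f+g)$ gives
$$q(a_1)-\langle a_1,a_2\rangle^2=\langle a_1,\dot a_2/g'\rangle^2 .$$
So, for a fixed generic $a_2$, the form $q-\langle\cdot,a_2\rangle^2$ is degenerate on $V_1$. Equivalently, $q$ is degenerate on $V_1+\mathbb Ra_2$. Its radical is a base point of the pencil lying on $a_2$. A pencil has at most two base points, so the pair is concurrent, a contradiction. Hence $g'=0$. The flow is conformal and preserves each leaf of $\mathcal F_1$, so it preserves $\mathcal F_2$.

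Conversely, suppose $g'=0$ and $N_1$ is a conic, with $V_1=p^\perp$. Then $\dot a_2$ is a nonzero multiple of $p$. From $a_2\perp\dot a_2$ we get $a_2\perp p$, and differentiating gives $p\perp p$. So $p$ is a common base point, a contradiction.

(d) Suppose one family, say $N_1$, is a pencil. Then $N_1\ne N_2$. Its flow fixes every base point of $\mathcal F_2$. If the pencil has base points, they are the only fixed points of its flow, so $\mathcal F_2$ has none.

Suppose both are conics, with $V_i=p_i^\perp$. The pairing $\langle a_1,a_2\rangle=\cos(f+g)$ has rank at most two on $V_1\times V_2$, so $p_1\perp p_2$. If $N_1=N_2$, or if both $p_i$ are null, then $p_1$ and $p_2$ span the same null line. This would be a common base point. ∎

## 5. Conjugate circles

Let $L=\operatorname{Sym}^2V/\mathbb Rq$, viewed as a space of polynomials in $\operatorname{Re}z,\operatorname{Im}z$. It contains $V$, because $1\in V$.

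**Lemma 7.** *Let $A_i(u_i)\in L$ be analytic and vanish on the leaf $u_i$ of $\mathcal F_i$. Suppose $A_1,A_2,A_3$ are linearly dependent, but generically pairwise independent. Then their values span a three-dimensional space. In its projectivization the Zariski closure of the three arcs is a cubic, and a component of degree $d$ contains exactly $d$ of the arcs.*

*Proof.* No arc is a point. No two arcs lie on one line, since two independent members of a fixed pencil do not both vanish at a generic point.

Apply $D_3$ to $A_3=\lambda A_1+\mu A_2$. It shows that $A_1,\dot A_1,A_2,\dot A_2$ are dependent. So the projection of either of the first two arcs from a tangent of the other is constant. If one of these arcs is not straight, it therefore spans a plane containing all tangents of the other. If both are straight, their lines meet. In either case all three arcs are coplanar.

The map sending $z$ to the line $A_1A_2$ is generically a local diffeomorphism to the dual plane, and it makes the web rectilinear. By (T2) the arcs lie on a cubic. A generic line in the image meets this cubic exactly in $A_1,A_2,A_3$, which gives the remaining assertions. ∎

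If $N$ lies in a plane $p^\perp$, then $a_1,a_2,a_3\in p^\perp\cap x^\perp$ are dependent, and Lemma 7 gives type I. **From now on $N$ is not planar.** In particular, the three foliations have no common base point.

Let $I$ be the set of indices $i$ whose complementary pair is not additive. For $i\in I$ put $a_i'=\sigma_ia_i$. For $J\subset I$ let $x_J$ be the image of $x$ under the product of the $\sigma_i$, $i\in J$, in any fixed order.

**Lemma 8.** *For $i\in I$, the circle $a_i'$ is real, depends only on $u_i$, and differs from $a_i$. The automorphism $\sigma_i$ exchanges these two circles. The point $x_J$ lies on $a_i$ exactly when $i\notin J$, and on $a_i'$ exactly when $i\in J$. In particular, the points $x_J$ are distinct.*

*Proof.* The circle $a_i'$ is the unique circle over $K_i$ through $\sigma_ix$, and it is determined by $\sigma_ix$ and its $D_i$-derivatives. This point is the second intersection of two real transversal circles. So $a_i'$ is real and generically analytic. Since $\sigma_i^2x=x$, the circle $\sigma_ia_i'$ is $a_i$.

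If $a_i'$ and $a_i$ coincided, then $a_1,a_2,a_3$ would have two common points and be dependent. By Lemma 7, $N$ would be planar.

The stated incidences follow by applying the automorphisms to $x\in a_i$. There are no others because $x_J$, like $x$, lies on only one circle over $K_i$. ∎

**Lemma 9.** *In Lemma 7, suppose that all arcs on a component $C$ of degree $d$ have the form $A_i=a_ia_i'$. Then the corresponding $N_i$ are one curve of degree $d$, on which $a_i\mapsto a_i'$ is a birational involution independent of $i$. No other foliation of the web belongs to this curve.*

*Proof.* Multiplication $\mathbb P^3\times\mathbb P^3\to\mathbb P(L\otimes\mathbb C)$ is a finite morphism pulling $\mathcal O(1)$ back to $\mathcal O(1,1)$. Its fibre over $a_ia_i'$ consists of $(a_i,a_i')$ and $(a_i',a_i)$.

Let $\widetilde C$ be the Zariski closure of one arc $(a_i,a_i')$. Applying $\sigma_i$ to its equations shows that it is invariant under exchange of the factors. So it is an irreducible double cover of $C$, and it contains all $d$ such arcs. The two projections pull $\mathcal O(1)$ back to bundles of equal degree, with sum $2d$. Hence
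$$\deg N_i\cdot\deg(\widetilde C\to N_i)=d.$$
The plane $x^\perp$ meets $N_i$ in a different point for each foliation belonging to it, and there are at least $d$ such foliations. All assertions follow. ∎

Suppose the curve in Lemma 9 is a line, a conic or a twisted cubic. Choose a complex parametrization $\ell(t)=\sum_{j=0}^dt^j\ell_j$ in which the involution is $t\mapsto-t$. Let $W_i$ be the complex span of the quadratic forms $\ell(t)\ell(-t)$. For $d=1,2,3$ it has the respective bases
$$\{\ell_0^2,\ \ell_1^2\},\qquad\{\ell_0^2,\ \ell_1^2-2\ell_0\ell_2,\ \ell_2^2\},\qquad\{\ell_0^2,\ \ell_1^2-2\ell_0\ell_2,\ \ell_2^2-2\ell_1\ell_3,\ \ell_3^2\}.\tag{5}$$
For $d\le2$, the only squares in $W_i$ are the multiples of $\ell_0^2$ and of $\ell_d^2$.

We now finish the proof of Theorem 1 according to the number of additive pairs.

## 6. No additive pair

By Lemma 8, the eight points $x_J$ and the six circles $a_i,a_i'$ form a Miquel configuration. Put $A_i=a_ia_i'$.

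Four of the points lie on the smooth conic $a_3$. The conics in its plane through them form a pencil, spanned by the restrictions of $A_1$ and $A_2$. Therefore $q=\lambda A_1+\mu A_2+a_3\ell$ for some linear form $\ell$. This form vanishes at the other four points, which span the plane of $a_3'$. So
$$q=\lambda A_1+\mu A_2+\nu A_3 .$$
Lemmas 7 and 9 apply. They show that $N$ has degree three, and that $q$ and all the $W_i$ lie in one four-dimensional space $W$ of quadratic forms. Since $N$ is not planar, there are four cases.

- **A twisted cubic.** By (5), $W=W_1$. This is VI(c).
- **A conic $N_1=N_2$ and a line $N_3$.** The space $W_1\cap W_3$ is nonzero and lies in $\operatorname{Sym}^2(V_1\cap V_3)\otimes\mathbb C$, so it is spanned by a square. We may take this square to be $\ell_0^2$. Then $W_3$ is spanned by $\ell_0^2$ and a square $\ell_3^2$, and $W=W_1+W_3$. This is VI(b).
- **Three lines, two of them skew.** The skew lines give a basis $\ell_0^2,\dots,\ell_3^2$ of $W$. Up to scale these are the only squares in $W$, so the third line joins two of the $\ell_j$. This is VI(a).
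- **Three lines through a point $\ell_0$.** The $W_i$ are independent modulo $\ell_0^2$. If exactly $n$ of them contain $\ell_0^2$, their sum has dimension $6$ for $n=0$ and $7-n$ otherwise. Hence $n=3$, and we get VI(a).

## 7. Exactly one additive pair

Let $(1,2)$ be the additive pair, so $I=\{1,2\}$. The four distinct points $x_J$ lie on $a_3$.

### 7.1. The pair is concurrent

Send the common base point to infinity. Then $a_1,a_1',a_2,a_2'$ are straight lines, while a generic $a_3$ is not. The three plane conics $a_1a_1'$, $a_2a_2'$, $a_3$ pass through the four points $x_J$, so they are dependent. By Lemma 7 they span a three-dimensional space $W$ of quadratic polynomials.

The equations of circles form a proper subspace of $W$, since $a_1a_1'$ is not one of them. Hence $N_3$ is a pencil.

Apply Lemma 9 to the rest of the cubic. If that is an irreducible conic, (5) gives VII(b). If it is two lines, then $W_1\cap W_2\ne0$ is spanned by the square of the common member of $N_1$ and $N_2$. This gives VII(a).

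### 7.2. The pair is proper

Take $s,t$ from Lemma 6(a). They are algebraic over $\mathbb C(z,\bar z)$, so $s\in K_1$ and $t\in K_2$. Clearing denominators, represent the point by a polynomial vector $x(s,t)$ of bidegree $(2,2)$. Put $s'=\sigma_1s\ne s$ and $t'=\sigma_2t\ne t$.

The nonzero polynomial $P(X,Y)=\langle a_3,x(X,Y)\rangle$ has coefficients in $K_3$ and vanishes on $\{s,s'\}\times\{t,t'\}$. By linear disjointness, $t$ and $t'$ are transcendental over $K_3$. Thus $P(X,t)$ and $P(X,t')$ are nonzero multiples of $(X-s)(X-s')$.

The $3\times3$ coefficient matrix of $P$ is therefore singular, and $1,\ s+s',\ ss'$ are linearly dependent over $K_3$. By linear disjointness they are dependent over $\mathbb C$. Since $s,s'$ are nonconstant, they are related by a fixed Möbius involution. The same holds for $t,t'$.

After complex Möbius changes of the parameters, $s'=-s$ and $t'=-t$. Then $P$ is even in each variable; we simply say *even*. So $\langle\ell,x(s,t)\rangle$ is even for every $\ell\in V_3$. The four vectors $x(\pm s,\pm t)$ span a three-dimensional space and differ by elements of $V_3^\perp$. Hence $N_3$ is a pencil.

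Choose the Möbius coordinate so that $\mathcal F_3$ is given by $|z|$, $\arg z$ or $\operatorname{Re}z$. Put $\zeta=\bar z,\ 1/\bar z,\ \bar z$ respectively. Write $z=f_1/f_2$ and $\zeta=g_1/g_2$, regarding $f_j,g_j$ as forms of bidegree $(1,1)$.

Suppose a product $fg$ of two such forms is even. Unique factorization leaves two possibilities:

- $f$ is reducible, and $g$ is proportional to $f(-s,-t)$;
- $f$ is irreducible, and $g$ is proportional to both $f(-s,t)$ and $f(s,-t)$. Then $f=As+Bt$ or $f=Ast+B$.

In the second case, scalings and inversions of $s,t$ reduce to $f=s+t$, $g=s-t$. These changes preserve evenness.

**$\mathcal F_3$ is given by $|z|$ or $\arg z$.** Here $f_1g_1$ and $f_2g_2$ are even. If $f_1,f_2$ are both reducible, then $z=\alpha(u_1)\beta(u_2)$, and the web has type V.

Suppose both are irreducible. Since $z,\zeta$ are independent, $f_1$ and $f_2$ have different shapes. Up to constant factors we may assume
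$$f_1=s+t,\quad g_1=s-t,\quad f_2=1+st,\quad g_2=1-st.$$
The products $f_jg_k$ represent $V\otimes\mathbb C$, which thus has the basis
$$\ell_0=2s(1-t^2),\quad \ell_1=(1+s^2)(1-t^2),\quad \ell_2=(1-s^2)(1+t^2),\quad \ell_3=2t(1-s^2).$$
The sphere is $\ell_1^2-\ell_0^2=\ell_2^2-\ell_3^2$. The pencils $N_1,N_3,N_2$ join consecutive basis vectors. This is VI(a).

Suppose exactly one is irreducible, say $f_1$. Up to constant factors,
$$\frac1z=\frac{(As+B)(Ct+D)}{s+t}=BC+AD+\frac{(Cs-D)(At-B)}{s+t},$$
$$\frac1\zeta=\frac{(As-B)(Ct-D)}{s-t}=BC-AD+\frac{(Cs-D)(At-B)}{s-t}.$$
So all circles $s=\text{const}$ and $t=\text{const}$ pass through one complex point. This point is real, because $\dim(V_1+V_2)\ge3$. That contradicts properness.

**$\mathcal F_3$ is given by $\operatorname{Re}z$.** Here $f_2g_2$ and $z+\zeta$ are even. If $f_2$ is irreducible, then up to additive constants
$$z=\frac{Ast+Bs+C}{s+t},\qquad \zeta=\frac{A'st+B's+C'}{s-t}.$$
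The coefficients of $s^2t,\ st^2,\ s,\ t$ in $(s^2-t^2)(z+\zeta)$ must vanish. This gives $A=A'=C=C'=0$. Then $z,\zeta$ depend only on $s/t$, which is impossible.

So $f_2$ is reducible. Then $z$ has the form (3), and
$$\zeta=A'\mu(-s)\nu(-t)+B'\mu(-s)+C'\nu(-t)+D'.$$
The odd parts of $\mu,\nu$ are nonzero. Denote their even parts by $\mu_e,\nu_e$. Evenness of $z+\zeta$ gives
$$A'=-A,\qquad 2A\nu_e=B'-B,\qquad 2A\mu_e=C'-C.$$
If $A\ne0$, then $\mu_e,\nu_e$ are constant, and by shifting $\mu,\nu$ we may take them to be zero. Then $z+\zeta$ is constant, which is impossible. Hence $A=0$, and the web has type V.

## 8. At least two additive pairs

Let $(1,2)$ and $(1,3)$ be additive.

**Lemma 10.** *If $(2,3)$ is not additive, there is a constant $k$ with*
$$\theta_2-\theta_1=f(u_1)+ku_2,\qquad\theta_3-\theta_1=g(u_1)-ku_3.$$
*In particular, $\langle a_2,a_3\rangle$ is a function of $u_2+u_3$.*

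*Proof.* We have $D_1(\theta_2-\theta_1)\in K_2$ and $D_1(\theta_3-\theta_1)\in K_3$. So $\sigma_1$ fixes their difference $D_1(\theta_3-\theta_2)$. By Lemma 5 it also changes the sign of this difference. Hence the two derivatives are equal, and they lie in $K_2\cap K_3=\mathbb C$. ∎

When $k\neq0$, we rescale the $u_i$ so that $k=1$.

### 8.1. Two pairs are proper

Let these be $(1,2)$ and $(1,3)$. If $N_1$ is a pencil, Lemma 6(c) gives type II. So let $N_1$ be a conic.

The curves $N_2,N_3$ are not both pencils. Otherwise Lemma 6(c) gives $\dot a_1\perp V_2+V_3$, and hence $\dim V_1\le2$.

Suppose one of them, say $N_2$, is a pencil. Its flow preserves $N_1$. It therefore fixes each of the finitely many cones $E-\lambda q=0$, where $E$ is the form of $N_1$. By Lemma 6(b) it preserves $N_3$. This is type II.

If all three are conics, the web has type IV unless $N_2=N_3$ and this family has no base point. We exclude that case. In it, $V_2=V_3$ is nondegenerate. By Lemma 6(d), $(2,3)$ is not additive, so Lemma 10 applies. By Lemma 6(c), $k=1$ and $f$ is nonconstant.

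Write $v=u_2$. The functions $\langle\ell,a_2(v)\rangle$, $\ell\in V$, form a three-dimensional space, spanned by those with $\ell=a_3(u_3)$. It is closed under differentiation, because
$$\langle a_3,\dot a_2\rangle=\langle\dot a_3,a_2\rangle.\tag{6}$$
It contains all the functions $\cos(f(u_1)+v)$, hence $\cos v$ and $\sin v$. Therefore
$$a_2=e_1\cos v+e_2\sin v+e_3e^{\kappa v}$$
for a real $\kappa$ and a basis $e_1,e_2,e_3$ of $V_2$. The identity $q(a_2)=1$ shows that the basis is orthogonal, that $q(e_1)=q(e_2)$, and that $\kappa\,q(e_3)=0$. Nondegeneracy gives $\kappa=0$.

Thus $\dot a_2=Ma_2$ for an infinitesimal rotation $M$, and (6) gives $\dot a_3=-Ma_3$. The rotation $e^{\tau M}$ sends $a_2(u_2),a_3(u_3)$ to $a_2(u_2+\tau),a_3(u_3-\tau)$. Its trajectories are therefore the leaves of $\mathcal F_1$. So $N_1$ is a pencil, a contradiction.

### 8.2. Exactly one pair is proper

Let $(1,3)$ be proper and $(1,2)$ concurrent at $P$. By Lemma 6(d), $\mathcal F_3$ has no base point. So $(2,3)$ is not additive, and Lemma 10 applies.

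If $N_1$ is a pencil, then $k=0$ by Lemma 6(c). Both angles are then constant along the leaves of $\mathcal F_1$, and the web has type II. Otherwise $N_1$ is a conic and $k=1$.

By Lemma 6(a), $z=\alpha(u_1)\beta(u_3)$ or $z=\alpha(u_1)+\beta(u_3)$, where $\alpha,\beta$ run along circles $\Gamma,\Gamma'$. If $P$ belonged to the group $\mathbb C^*$, respectively $\mathbb C$, we would have $\Gamma'=P/\Gamma$, respectively $\Gamma'=P-\Gamma$. Then $P$ would be a base point of $\mathcal F_3$.

So we may assume $P=\infty$. Then $\Gamma'$ is a straight line, while $\Gamma$ is not. Let $\Gamma$ have centre $m$ and radius $r$. Since $N_1$ is not a pencil, we are in the product case and $0\notin\Gamma'$. Normalize $\beta=e^{\mathrm i\omega}/\cos\omega$.

Write the lines of $\mathcal F_2$ as $\operatorname{Re}(ze^{-\mathrm i\psi})=h$. Modulo functions of $u_1$, we have $\theta_1=0$, $\theta_2=\psi$ and $\theta_3=\omega$. By Lemma 10, $\psi=u_2$ and $\omega=-u_3$ up to constants. The circle $a_3$ has centre $m\beta$ and radius $r|\beta|$, so
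$$\pm r\langle a_2,a_3\rangle=\operatorname{Re}\big(me^{\mathrm i(\omega-\psi)}\big)-h(\psi)\cos\omega .$$
This must be a function of $\psi-\omega$. Hence $h'(\psi)\cos\omega=h(\psi)\sin\omega$, so $h=0$. Thus $\mathcal F_2$ is $\arg z=\text{const}$, and the web has type V.

### 8.3. No pair is proper

The pairs $(1,2)$ and $(1,3)$ are concurrent at distinct points, which we place at $\infty$ and $0$. So $\mathcal F_1$ consists of the lines through $0$.

If $(2,3)$ is also concurrent, the web has type III. Otherwise Lemma 10 applies, and $k=0$ gives type II.

Let $k=1$. Write the circles of $\mathcal F_2$ and $\mathcal F_3$ as
$$\operatorname{Re}(ze^{-\mathrm i\psi})=h,\qquad \operatorname{Re}(ze^{-\mathrm i\omega})=c|z|^2.$$
Then $\theta_2=\psi$ and $\theta_3=2\arg z-\omega+\pi$. So $\psi=u_2$ and $\omega=u_3$ up to constants. The function
$$\langle a_2,a_3\rangle=\cos(\omega-\psi)-2c(\omega)h(\psi)$$
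depends only on $\psi+\omega$. This gives $ch'-c'h=\sin(\omega-\psi)$.

Hence $h,h'$ span the same space as $\cos\psi,\sin\psi$. After a rotation and a homothety, $h=\cos\psi$, and then $c=\cos\omega$. Both families pass through $z=1$, so $(2,3)$ is concurrent after all.

This completes the proof of Theorem 1. ∎

## 9. Proofs of the corollaries

**Corollary 2.** In type II, each of the pairs $(1,2)$, $(1,3)$ is parametrized by a sum or product of two circles. In type V the same holds for $(1,2)$. Formula (4) then bounds the degrees by two. For the other types the assertions can be read from the list. Type VI(c) and Wunderlich's web attain the bounds. ∎

**Corollary 3.** By Theorem 1, an irreducible non-planar polar curve has type VI(c). So (1) holds, at first with complex data.

Identify a point $x$ with the cubic polynomial $p(t)=\langle\ell(t),x\rangle$. If its roots are $t_1,t_2,t_3$, then (1) reads
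$$\lambda_0e_3+\lambda_1e_2+\lambda_2e_1+\lambda_3=0,\tag{7}$$
where the $e_j$ are the elementary symmetric functions of $t_1^2,t_2^2,t_3^2$. The second intersection of the circles $t_2,t_3$ therefore has roots $-t_1,t_2,t_3$. So the involution $t\mapsto-t$ is determined by $N$ and the sphere. In particular, it is real.

Suppose its fixed points were not real. In a suitable real parameter it would be $t\mapsto-1/t$. The map $J:p(t)\mapsto t^3p(-1/t)$ is real and has eigenvalues $\pm\mathrm i$. Its eigenspaces are the even and odd polynomials in the original parameter, which are orthogonal by (1). Hence $q(Jx)=-q(x)$. This is impossible in signature $(3,1)$.

We may therefore take $t$, the $\ell_j$ and the $\lambda_j$ real. Möbius classes correspond to vectors $\lambda$ modulo a common nonzero factor and the changes $t\mapsto\rho t$, $t\mapsto1/t$. These act by $\lambda_j\mapsto\rho^{2j}\lambda_j$ and by reversing the order.

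The form (1) is the orthogonal sum of binary forms in $(\ell_0,\ell_2)$ and $(\ell_1,\ell_3)$. It defines a sphere exactly when
$$(\lambda_0\lambda_2-\lambda_1^2)(\lambda_1\lambda_3-\lambda_2^2)<0.\tag{8}$$

A real web requires a two-dimensional set of solutions of (7) with all $t_i^2>0$. For this, the $\lambda_j$ must take both signs. Conversely, each of $1,e_1,e_2,e_3$ dominates the others somewhere in the positive octant. So if both signs occur, the left side of (7) changes sign there. We obtain an open subset of the sphere on which all roots are real. Generically they are distinct and nonzero. Any two of the three circles then meet in two distinct points, so they are transversal.

It remains to normalize $\lambda$.

- If $\lambda_1\lambda_2<0$, scale it to $(\mu,-1,1,-\nu)$. Reversal exchanges $\mu$ and $\nu$, and (8) becomes $(\mu-1)(\nu-1)<0$. This is family 1.
- If $\lambda_1\lambda_2>0$, scale it to $(\mu,1,1,\nu)$. In the same way we may take $\mu<1<\nu$. Both signs occur exactly when $\mu<0$. This is family 2.
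- If $\lambda_1\lambda_2=0$, reverse if necessary so that $\lambda_1=0$. Then (8) means $\lambda_0\lambda_2>0$. Scaling and the sign condition give family 3.

In each case the normalized vector is unique. ∎
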